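\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\diag}{\mathop{\rm diag}\nolimits}
\newcommand{\spec}{\mathop{\rm spec}\nolimits}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\II}{{\rm II}_1}

\newtheorem{mainthm}{Theorem}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\Pf}{\medskip\noindent\emph{Proof}. }
\newcommand{\EPf}{\hfill$\Box$\medskip}

\begin{document}

\title[Symmetries and Commutators in Finite Factors]
{Products of Symmetries and Commutators in Factors of Type $\II$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unitary in a von Neumann algebra of type $\II$ is a product of four symmetries, which is optimal, and is a single commutator of unitaries. In a $\II$ factor, an invertible element is a single commutator precisely when its Fuglede--Kadison determinant is one. The main tool is the deformation theory of products of unitary matrices, carried out with operator coefficients.
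\end{abstract}

\maketitle

\section{Introduction}

Let $U(M)$ and $GL(M)$ denote the unitary and the invertible elements of a von Neumann algebra $M$. A \emph{symmetry} is a unitary $s$ with $s^2=1$, and a \emph{commutator} is an element $[x,y]=xyx^{-1}y^{-1}$. Two classical questions ask how many symmetries, and how many commutators, are needed to write a given unitary. On an infinite dimensional Hilbert space the first number is four, by a theorem of Halmos and Kakutani \cite{HK} that Fillmore \cite{Fi} extended to all properly infinite algebras. Commutators on Hilbert space were treated by Brown and Pearcy \cite{BP}. For unitary matrices, four symmetries or one commutator suffice as soon as the determinant permits \cite{Ra, Go}.

The remaining case is type $\II$. Here the determinant imposes no condition on a unitary, but the trace leaves no room for the shifts that are used in the infinite case. Our main result answers both questions.

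\begin{mainthm}[cf.\ Section \ref{S:proof}] \label{T:main}
Let $M$ be a von Neumann algebra of type $\II$. Every $u\in U(M)$ is a product of four symmetries of $M$, and $u=[v,w]$ for some $v,w\in U(M)$.
\end{mainthm}

We also treat invertible elements. If $M$ is a $\II$ factor with tracial state $\tau$, the Fuglede--Kadison determinant $\Delta(x)=\exp\tau(\log|x|)$ is a homomorphism $GL(M)\to\R_{>0}$ \cite{FK}. The following is the analogue of Shoda's theorem \cite{Sh} for complex matrices.

\begin{mainthm}[cf.\ Section \ref{S:invertible}] \label{T:invertible}
Let $M$ be a $\II$ factor. An element $x\in GL(M)$ is a commutator of two elements of $GL(M)$ if and only if $\Delta(x)=1$.
\end{mainthm}

Broise \cite{Br} showed that the unitary group of a $\II$ factor is perfect and is generated by symmetries. Fack and de la Harpe \cite{FH} identified the kernel of $\Delta$ with the commutator subgroup of $GL(M)$. Dowerk and Thom \cite{DT} proved that each nontrivial conjugacy class of the projective unitary group, together with its inverse, generates that group in boundedly many steps. The closest result to Theorem \ref{T:main} is due to Bhat, Nayak and Shankar \cite{BNS}. They proved that six symmetries always suffice in type $\II$, that four suffice for unitaries with finite spectrum, and that products of three are not even norm dense. The additive problem, whether every element of trace zero has the form $xy-yx$, was studied by Dykema and Skripka \cite{DS} and solved by Wen, Fang and Yao \cite{WFY}. To the best of our knowledge, the optimal number of symmetries and both multiplicative single commutator problems have remained open. The difficulty is that unitaries with the same diffuse spectral distribution need not be conjugate, so that approximation by matrices does not by itself solve any equation exactly.

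Our approach comes from the work of Falbel and Wentworth \cite{FW} on relations $A_1\cdots A_\ell=1$ among unitary matrices in given conjugacy classes. They realize such a relation as a polygon whose sides are products of two involutions. At an irreducible configuration they show that bending and twisting deformations produce every variation of the conjugacy classes \cite[Propositions 4.2 and 4.3]{FW}. They then build larger polygons by gluing smaller ones along a diagonal \cite[Proposition 5.1]{FW}. Related methods give the involution length of $PU(2,1)$ \cite{PW}; see \cite{WY} for $PU(n,1)$.

In Section \ref{S:deformation} we apply this deformation argument to matrices with entries in a $C^*$-algebra $N$. Over $\C$, conjugating the sides of an irreducible polygon moves their product in every direction except that of the determinant. Over $N$ the missing direction is a copy of the self-adjoint part of $N$. It cannot be removed, but it can be confined to one diagonal entry (Proposition \ref{P:open}). With $3\times3$ matrices we can therefore prescribe a product of conjugacy classes exactly on two thirds of the space. In Section \ref{S:proof} we glue infinitely many such polygons, each correcting the uncontrolled third of the one before. The use of geometrically shrinking corners goes back to \cite{Br, FH}. Section \ref{S:invertible} deduces Theorem \ref{T:invertible} from Theorem \ref{T:main}, by means of triangular factorizations in the manner of Sourour \cite{So}. Section \ref{S:examples} contains examples and an application to word maps.

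Some natural questions are not answered here. We do not describe the product of two arbitrary conjugacy classes of $U(M)$. Theorem \ref{T:invertible} is proved only for factors, and without norm estimates. We also do not know whether every nontrivial word map is onto $U(M)$.

Both assertions of Theorem \ref{T:main} come from a single statement. It says that a non-scalar unitary can be cut into the sides of a closed polygon.

\begin{mainthm} \label{T:polygon}
Let $M$ be a $\II$ factor and let $u\in U(M)$ be non-scalar. For every sufficiently large $n$ there is an identification $M=M_n(N)$, with $N$ a $\II$ factor, under which
$$
u=\diag(u_1,\ldots,u_n)\ ,\qquad u_1u_2\cdots u_n=1\ .
$$
In particular, $u$ is a product of two unitaries of order $n$, in each of which every $n$-th root of unity has a spectral projection of trace $1/n$.
\end{mainthm}

See Section \ref{S:proof} for the proof.

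\section{Unitaries in Finite Factors} \label{S:unitary}

\subsection{Blocks}

Unless stated otherwise, $M$ is a $\II$ factor with tracial state $\tau$, and $\T$ is the unit circle. We use the following standard facts \cite{KR}. Projections of equal trace are equivalent. Every nonzero corner $pMp$ is a $\II$ factor. Any $n$ orthogonal projections of trace $1/n$ are the diagonal matrix units of an identification $M=M_n(N)$. The hyperfinite $\II$ factor embeds unitally in $M$.

A \emph{block} is a unitary $x$ of a corner $pMp$. Its \emph{support} is $p$ and its \emph{size} is $\tau(p)$. We write $x\sim y$ if $y=vxv^*$ for a partial isometry $v\in M$ from the support of $x$ onto the support of $y$. For blocks of size one this is conjugacy in $U(M)$. The sum of blocks with orthogonal supports is written with $\oplus$. The relation $\sim$ is compatible with countable direct sums, since the partial isometries may be added in the strong topology. Norms, inverses and determinants of elements of a corner are always computed in that corner.

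\begin{lem} \label{L:cut}
Let $x\in pMp$ be normal, and let $t_0,t_1,\ldots$ be finitely or countably many positive numbers with sum $\tau(p)$. Then $p$ is the sum of orthogonal projections $p_k$ which commute with $x$ and have $\tau(p_k)=t_k$. If $x$ is self-adjoint and $\tau(x)=0$, we may also arrange that $\tau(xp_k)=0$ for all $k$.
\end{lem}

\Pf
A maximal abelian subalgebra of $pMp$ containing $x$ has no minimal projections, so $\tau$ is a nonatomic measure on its projections. We choose the $p_k$ there, one after another. For the last assertion, apply Lyapunov's convexity theorem at each step to the vector measure $q\mapsto(\tau(q),\tau(xq))$.
\EPf

We refer to this operation as \emph{cutting}.

\subsection{Polygons and involutions}

The next lemma is classical. The partial products $p_j$ are the vertices of the polygon, and each side is determined by two consecutive vertices.

\begin{lem} \label{L:polygon}
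Let $N$ be a unital $C^*$-algebra, and let $z_1,\ldots,z_n\in N$ be invertible with $z_1\cdots z_n=1$. Put $p_j=z_1\cdots z_j$ and $D=\diag(p_1,\ldots,p_n)$. Then, for a permutation matrix $S$ of an $n$-cycle,
\begin{equation} \label{E:polygon}
\diag(z_1,\ldots,z_n)=[S,D^{-1}]=S\cdot(D^{-1}S^{-1}D)\ .
\end{equation}
If the $z_j$ are unitary, this matrix is a product of four symmetries.
\end{lem}

\Pf
Put $p_0=p_n=1$, and choose $S$ with $SDS^{-1}=\diag(p_0,\ldots,p_{n-1})$. Then \eqref{E:polygon} says that $z_j=p_{j-1}^{-1}p_j$. An $n$-cycle is a product of two permutations of square one. Hence $S$, $S^{-1}$ and their unitary conjugates are products of two symmetries.
\EPf

\subsection{Scalars and finite spectra}

Let $\Gamma$ be a countable dense subgroup of $\R/\Z$. The maps $t\mapsto\pm t+\gamma$, $\gamma\in\Gamma$, form an amenable group. Its action on $\R/\Z$ is measure preserving, ergodic and essentially free. By Connes' theorem \cite{Co}, the crossed product of $L^\infty(\R/\Z)$ by this group is the hyperfinite $\II$ factor. We may therefore regard it as a subfactor of $M$.

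\begin{lem} \label{L:scalar}
\begin{enumerate}
\item Every $\lambda\in\T$ is a commutator in $U(M)$ and a product of four symmetries.
\item Let $h\in M$ be self-adjoint, with finite spectrum and $\tau(h)=0$. Then $e^h=[w,e^f]$, with $w$ unitary, $f$ self-adjoint and $\|f\|\leq2\|h\|$.
\end{enumerate}
\end{lem}

\Pf
(1) Write $\lambda=e^{2\pi i\theta}$, take $\Gamma$ containing $\theta$, and let $v(t)=e^{2\pi it}$. Translation by $\theta$ gives a unitary $w$ with $wvw^*=\lambda v$, so $\lambda=[w,v]$. The reflections $t\mapsto-t$ and $t\mapsto2\theta-t$ give symmetries $s$, $s'$ with $svs=v^*$ and $s'(\lambda v^*)s'=(\lambda v^*)^*$. Thus $vs$ and $\lambda v^*s'$ are symmetries, and $\lambda=(vs)\,s\,(\lambda v^*s')\,s'$.

(2) If $h\neq0$, it has eigenvalues $\beta>0$ and $-\beta'<0$. Take subprojections of the two spectral projections with traces in the ratio $\beta':\beta$, exhausting at least one of them. This splits off a summand of trace zero, and we repeat. Passing to corners, we are reduced to the case $h=c(q-\alpha)$, where $q$ is a projection of trace $\alpha\in(0,1)$ and $c=\beta+\beta'$.

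Take $\Gamma$ containing $\alpha$. After a conjugation, $q$ is the indicator function of $[0,\alpha)$. If $\{t\}$ denotes the fractional part, then $\{t-\alpha\}-\{t\}=q(t)-\alpha$. So we may take $f(t)=c\{t\}$, and for $w$ the unitary of a translation.
\EPf

\section{Deformations of Products of Unitaries} \label{S:deformation}

\subsection{The deformation space}

A tuple $a_1,\ldots,a_m\in U(n)$ is \emph{irreducible} if only scalars commute with all of its members. Put $b_j=a_ja_{j+1}\cdots a_m$, $b_{m+1}=1$ and $a=b_1$. For $X_j\in{\mathfrak u}(n)$ and $Y\in{\mathfrak u}(1)$, consider
\begin{equation} \label{E:deform}
a^{-1}\,(e^{X_1}a_1e^{-X_1})\cdots(e^{X_m}a_me^{-X_m})\,\diag(1,\ldots,1,e^Y)\ .
\end{equation}
The $X_j$ bend the polygon without changing the conjugacy classes of its sides. The variable $Y$ changes the determinant, and so takes the place of the twisting in \cite{FW}. The derivative of \eqref{E:deform} at the origin is
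\begin{equation} \label{E:linear}
{\mathcal L}(X_1,\ldots,X_m,Y)=\sum_{j=1}^m\bigl(b_j^{-1}X_jb_j-b_{j+1}^{-1}X_jb_{j+1}\bigr)+YE_{nn}\ ,
\end{equation}
where $E_{nn}$ is the last diagonal matrix unit.

\begin{lem}[{cf.\ \cite[Proposition 4.2]{FW}}] \label{L:span}
If the tuple is irreducible, then ${\mathcal L}$ maps the subspace $Y=0$ onto ${\mathfrak{su}}(n)$. Consequently, ${\mathcal L}$ is onto ${\mathfrak u}(n)$.
\end{lem}

\Pf
An element $Z\in{\mathfrak u}(n)$ is orthogonal to the image of this subspace, for the trace form, exactly when $b_jZb_j^{-1}=b_{j+1}Zb_{j+1}^{-1}$ for all $j$. As $b_{m+1}=1$, this means that $Z$ commutes with every $b_j$, hence with every $a_j$. So the orthogonal complement consists of the scalars. Finally, $E_{nn}$ has nonzero trace.
\EPf

For the rest of this section we fix distinct $\lambda_1,\lambda_2\in\T$, and set
$$
c=\diag(\lambda_1,\lambda_2,\lambda_2)\in U(3)\ .
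$$

\begin{lem} \label{L:model}
There is an integer $m$ with the following property. For each $\mu\in\T$ there is an irreducible tuple $a_1,\ldots,a_m$ of conjugates of $c$ such that $a_1\cdots a_m=\diag(\mu,\mu,\nu)$ for some $\nu\in\T$.
\end{lem}

\Pf
Choose conjugates $a_1,a_2,a_3$ of $c$ whose $\lambda_1$-eigenlines span $\C^3$ and are pairwise non-orthogonal. A self-adjoint matrix commuting with these three preserves the lines, and has the same eigenvalue on each. So the triple is irreducible.

By Lemma \ref{L:span}, the products of three conjugates of $c$ include a set $a_1a_2a_3B$, where $B$ is a conjugation invariant neighborhood of $1$ in $SU(3)$. Since $SU(3)$ is compact and connected, $B^j=SU(3)$ for some $j$. Hence every unitary matrix of determinant $(\det c)^{3j}$ is a product of $3j$ conjugates of $c$. Let $m=3j+3$ and $\nu=\mu^{-2}(\det c)^m$. We can then choose $a_4,\ldots,a_m$ with product $(a_1a_2a_3)^{-1}\diag(\mu,\mu,\nu)$.
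\EPf

\subsection{Bending with operator coefficients}

Scalar matrices are regarded as elements of $M_n(N)$ in the usual way.

\begin{prop} \label{P:open}
Let $a_1,\ldots,a_m\in U(n)$ be irreducible, with product $a$. There is $\varepsilon>0$ such that the following holds for every unital $C^*$-algebra $N$. If $g_1,\ldots,g_m,d\in M_n(N)$ are unitaries with $\|g_j-a_j\|<\varepsilon$ and $\|d-a\|<\varepsilon$, then
$$
(h_1g_1h_1^*)\cdots(h_mg_mh_m^*)=d\cdot\diag(1,\ldots,1,r)
$$
for some unitaries $h_j\in M_n(N)$ and $r\in N$.
\end{prop}

\Pf
Let $\xi=(X_1,\ldots,X_m,Y)$, with $X_j\in M_n(N)$ and $Y\in N$ skew-adjoint, and give such tuples the maximum norm. For $\xi$ and $\varepsilon$ small, the power series for the logarithm defines a skew-adjoint element
$$
F(\xi)=\log\Bigl(d^{-1}\,(e^{X_1}g_1e^{-X_1})\cdots(e^{X_m}g_me^{-X_m})\,\diag(1,\ldots,1,e^Y)\Bigr)\ .
$$
It is enough to find a zero of $F$, for then $h_j=e^{X_j}$ and $r=e^{-Y}$ will do.

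When $g_j=a_j$ and $d=a$, we have $F(0)=0$, and the derivative $DF(0)$ is given by formula \eqref{E:linear}. Call this operator ${\mathcal L}_N$. The skew-adjoint part of $M_n(N)$ is ${\mathfrak u}(n)\otimes_\R N_{sa}$, where $N_{sa}$ is the self-adjoint part of $N$, and ${\mathcal L}_N={\mathcal L}\otimes{\rm id}$. By Lemma \ref{L:span}, ${\mathcal L}$ has a real linear right inverse. Tensoring it with the identity gives a right inverse ${\mathcal R}$ of ${\mathcal L}_N$ with $\|{\mathcal R}\|\leq C$, where $C$ does not depend on $N$.

The map $F$ is built from products, exponentials and the logarithmic series. The moduli of continuity of $F$ and $DF$, as functions of $(\xi,g_1,\ldots,g_m,d)$ near $(0,a_1,\ldots,a_m,a)$, are therefore bounded independently of $N$. So we can choose first $\rho>0$ and then $\varepsilon>0$, both independent of $N$, such that
$$
\|DF(\xi)-{\mathcal L}_N\|\leq\frac1{2C}\quad\text{for }\|\xi\|\leq\rho\ ,\qquad\|F(0)\|\leq\frac{\rho}{2C}\ .
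$$
On the ball of skew-adjoint $Z$ with $\|Z\|\leq\rho/C$, the map $Z\mapsto Z-F({\mathcal R}Z)$ has derivative $({\mathcal L}_N-DF({\mathcal R}Z)){\mathcal R}$, of norm at most $1/2$. It moves the origin by at most $\rho/2C$. It is thus a contraction of the ball into itself, and its fixed point satisfies $F({\mathcal R}Z)=0$.
\EPf

\subsection{Prescribing two thirds of a product}

\begin{dfn} \label{D:split}
A block $g$ is \emph{$\varepsilon$-split} if $g=g'\oplus g''$, where $g''$ has twice the size of $g'$, $\|g'-\lambda_1\|<\varepsilon$, and $\|g''-\lambda_2\|<\varepsilon$.
\end{dfn}

By cutting $g'$ and $g''$ in the same proportions, we can cut an $\varepsilon$-split block into $\varepsilon$-split blocks of any prescribed sizes.

\begin{prop} \label{P:twothirds}
There are $m$ and $\varepsilon>0$, depending only on $\lambda_1$ and $\lambda_2$, with the following property. Let $P$, $Q$ be orthogonal projections in a $\II$ factor with $\tau(P)=2\tau(Q)>0$. Let $d$ be any block with support $P$, and let $g_1,\ldots,g_m$ be $\varepsilon$-split blocks of size $\tau(P+Q)$. Then there are blocks $\tilde g_j\sim g_j$ with support $P+Q$, and a block $d'$ with support $Q$, such that
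$$
\tilde g_1\cdots\tilde g_m=d\oplus d'\ .
$$
\end{prop}

\Pf
Take $m$ from Lemma \ref{L:model}. For each $\mu\in\T$ fix a tuple as in that lemma, and let $\varepsilon_\mu$ be the constant that Proposition \ref{P:open} assigns to it. Finitely many of the discs $|z-\mu|<\varepsilon_\mu/2$ cover $\T$. Let $\mu_1,\ldots,\mu_l$ be their centers, and let $\varepsilon$ be the least of the $\varepsilon_{\mu_i}$.

By the spectral theorem, $d$ is a direct sum of at most $l$ blocks $d_i$ with $\|d_i-\mu_i\|<\varepsilon_{\mu_i}$. Cut $Q$ and each $g_j$ in the same proportions as $P$. It suffices to treat the summands separately, so we may assume that $\|d-\mu\|<\varepsilon_\mu$ for one of the centers $\mu$. Let $a_1,\ldots,a_m$ be the corresponding tuple.

Identify the corner of $P+Q$ with $M_3(N)$, so that $P=E_{11}+E_{22}$ and $Q=E_{33}$. Each $g_j$ is equivalent to a unitary of $M_3(N)$ within $\varepsilon$ of $c$, and hence to one within $\varepsilon$ of $a_j$. Moreover, $d\oplus\nu$ is within $\varepsilon_\mu$ of $a_1\cdots a_m=\diag(\mu,\mu,\nu)$. Proposition \ref{P:open} now gives conjugates with product $d\oplus\nu r$.
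\EPf

\section{Proof of the Main Theorem} \label{S:proof}

We first describe the gluing, in a form that will be used again in Section \ref{S:invertible}. Let $z=\bigoplus_{k\geq0}z_k$, where $z_k\in GL(P_kMP_k)$ and the $P_k$ are orthogonal projections of trace $2^{-k-1}$. Let $y_0\in GL(P_0MP_0)$. Suppose that for each $k$ we have a rule producing $d_k'\in GL(P_{k+1}MP_{k+1})$ from $d_k\in GL(P_kMP_k)$. Define recursively
\begin{equation} \label{E:recursion}
d_0=z_0y_0^{-1}\ ,\qquad
d_k=\begin{cases}(d'_{k-1})^{-1}z_k&\text{if $k$ is odd,}\\ z_k(d'_{k-1})^{-1}&\text{if $k\geq2$ is even.}\end{cases}
\end{equation}
If all these elements and their inverses are uniformly bounded, then multiplying on each $P_k$ shows that
\begin{equation} \label{E:gluing}
z=\Bigl(\,\bigoplus_{k\text{ even}}(d_k\oplus d_k')\Bigr)\Bigl(y_0\oplus\bigoplus_{k\text{ odd}}(d_k\oplus d_k')\Bigr)\ .
\end{equation}

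\begin{thm} \label{T:cover}
Let $m$ and $\varepsilon$ be as in Proposition \ref{P:twothirds}, and let $g_1,\ldots,g_{2m}$ be $\varepsilon$-split unitaries of a $\II$ factor $M$. Then every $z\in U(M)$ can be written $z=\tilde g_1\cdots\tilde g_{2m}$ with $\tilde g_j\sim g_j$.
\end{thm}

\Pf
Cut $z$ into blocks $z_k$ with supports $P_k$ of trace $2^{-k-1}$. For $j\leq m$, cut $g_j$ into $\varepsilon$-split blocks $g_{j,k}$ of size $\tau(P_k+P_{k+1})$, one for each even $k$. For $j>m$, cut $g_j$ into an $\varepsilon$-split block of size $\tau(P_0)$ and $\varepsilon$-split blocks $g_{j,k}$ of size $\tau(P_k+P_{k+1})$, one for each odd $k$. In both cases the sizes add up to one.

Move the first blocks of $g_{m+1},\ldots,g_{2m}$ to $P_0$ by arbitrary partial isometries, and let $y_0$ be their product. Now run the recursion \eqref{E:recursion}. At step $k$ we apply Proposition \ref{P:twothirds} to $d_k$ and the $m$ blocks $g_{j,k}$, with $P=P_k$ and $Q=P_{k+1}$. It moves these blocks to $P_k+P_{k+1}$ so that their product is $d_k\oplus d_k'$, and this defines $d_k'$.

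Let $\tilde g_j$ be the direct sum of the moved blocks of $g_j$. Their supports are orthogonal and have sum $1$, so $\tilde g_j$ is a unitary conjugate to $g_j$. The products $\tilde g_1\cdots\tilde g_m$ and $\tilde g_{m+1}\cdots\tilde g_{2m}$ are the two factors in \eqref{E:gluing}.
\EPf

\noindent\emph{Proof of Theorem \ref{T:polygon}.}
Choose distinct $\lambda_1,\lambda_2\in\spec(u)$, and let $m$, $\varepsilon$ be the constants of Proposition \ref{P:twothirds}. Decreasing $\varepsilon$, we may assume that $\varepsilon<|\lambda_1-\lambda_2|$. The spectral projections of $u$ for the open discs of radius $\varepsilon/2$ about $\lambda_1$ and $\lambda_2$ are orthogonal and nonzero. Let $t>0$ be the smaller of their traces.

Let $n\geq2m/t$. From these two spectral projections we can cut $2m$ blocks of $u$ that are $\varepsilon$-split and have size $1/n$. Cut what remains of $u$ into $n-2m$ blocks of size $1/n$. We obtain an identification $M=M_n(N)$ with $u=\diag(u_1,\ldots,u_n)$, where $u_1,\ldots,u_{2m}$ are $\varepsilon$-split unitaries of $N$. By Theorem \ref{T:cover}, applied in $N$, suitable conjugates of these have product $(u_{2m+1}\cdots u_n)^{-1}$. Changing the identification by a diagonal unitary, we get $u_1\cdots u_n=1$. The last assertion follows from \eqref{E:polygon}.
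\EPf

\noindent\emph{Proof of Theorem \ref{T:main}.}
Suppose first that $M$ is a factor. Scalars are covered by Lemma \ref{L:scalar} (1), and all other unitaries by Theorem \ref{T:polygon} and Lemma \ref{L:polygon}.

A general algebra of type $\II$ is a direct product of algebras with faithful normal tracial states. Unitary solutions in these can be assembled, so we may assume that $M$ has such a state. Repeated halving gives an increasing sequence of unital copies of $M_{2^k}(\C)$ in $M$. Replace $M$ by the von Neumann subalgebra generated by these and by $u$. It has separable predual and is finite. It has no summand of type I, because it contains unital matrix algebras of arbitrarily large size.

By reduction theory \cite[Chapter 14]{KR}, $M$ is now a direct integral of $\II$ factors $M_\omega$ over a standard probability space $\Omega$. After discarding a null set, we may assume that they act on a fixed separable Hilbert space $H$, that $u$ is given by a Borel field $u_\omega$, and that countably many Borel fields $y_i(\omega)$ generate the commutants $M_\omega'$. Give $U(H)$ the strong topology, in which it is a Polish group. Consider the set of $(\omega,v,w)\in\Omega\times U(H)^2$ such that $v$ and $w$ commute with all $y_i(\omega)$ and $[v,w]=u_\omega$. This set is Borel, and by the factor case it projects onto $\Omega$. The von Neumann measurable selection theorem gives a measurable section, which defines $v,w\in U(M)$ with $[v,w]=u$. The same argument applies to the equations $s_1s_2s_3s_4=u$, $s_i^2=1$.
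\EPf

\section{Invertible Elements} \label{S:invertible}

The proof of Theorem \ref{T:invertible} has two steps. We first bound the number of commutators by a constant that is the same for all $\II$ factors. We then show that any such bound can be halved.

\subsection{A uniform bound}

The following is a quantitative form of the theorem of Fack and de la Harpe \cite{FH}. We include a proof because the uniformity is essential.

\begin{prop} \label{P:seven}
If $x\in GL(M)$ and $\Delta(x)=1$, then $x$ is a product of seven commutators.
\end{prop}

\Pf
We begin with a substitute for Proposition \ref{P:twothirds}. Let $P$, $Q$ be orthogonal projections with $\tau(P)=2\tau(Q)>0$, and let $d\in GL(PMP)$ satisfy $\Delta(d)=1$ and $\|d^{\pm1}\|\leq K$.

\medskip\noindent{\bf Claim:} There is $d'\in GL(QMQ)$, with $\Delta(d')=1$ and $\|(d')^{\pm1}\|\leq2$, such that $d\oplus d'$ is a product of three commutators in the corner of $P+Q$. The entries of these commutators, and their inverses, are bounded in terms of $K$ alone.
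\medskip

Write $d=ve^h$, with $v$ unitary and $h$ self-adjoint. Then $\tau(h)=0$ and $\|h\|\leq\log K$. Partition the spectrum of $h$ by finitely many intervals of length at most $1/4$, and replace $h$ by its mean value on each nonzero spectral projection. This gives $h=h_0+h_1$, where the two terms commute and have trace zero, $h_0$ has finite spectrum, $\|h_0\|\leq\|h\|$, and $\|h_1\|\leq1/4$.

Cut $e^{h_1}$ into two halves, and identify the corner of $P+Q$ with $M_3(N)$ so that $Q=E_{33}$ and $e^{h_1}=\diag(b_1,b_2)$. Put $d'=(b_1b_2)^{-1}$. Then $\Delta(d')=1$ and $\|(d')^{\pm1}\|\leq e^{1/2}<2$. We have
$$
d\oplus d'=(v\oplus1)\,(e^{h_0}\oplus1)\,\diag(b_1,b_2,d')\ .
$$
The three factors are commutators with the required bounds, by Theorem \ref{T:main}, Lemma \ref{L:scalar} (2) and Lemma \ref{L:polygon}, respectively. This proves the claim.

Now let $x=uz$ be the polar decomposition. The unitary $u$ is a commutator, and $\tau(\log z)=0$. By Lemma \ref{L:cut}, $z=\bigoplus z_k$ with supports of trace $2^{-k-1}$ and $\Delta(z_k)=1$. Run the recursion \eqref{E:recursion} with $y_0=1$, using the claim to produce $d_k'$. Inductively, $\Delta(d_k)=1$ and $\|d_k^{\pm1}\|\leq2\max(\|z\|,\|z^{-1}\|)$. The bounds in the claim are thus independent of $k$, and we may take direct sums. So each factor in \eqref{E:gluing} is a product of three commutators.
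\EPf

\subsection{Triangular factorizations}

Let $N$ be a $\II$ factor. We say that an invertible $x\in M_n(N)$ \emph{admits the pivots} $z_1,\ldots,z_n\in GL(N)$ if it is similar to
$$
T_-\diag(z_1,\ldots,z_n)\,T_+\ ,
$$
where $T_-$ is lower triangular, $T_+$ is upper triangular, and both have ones on the diagonal. The next two lemmas adapt the method of Sourour \cite{So}. For related results over rings of stable rank one and over division rings, see \cite{VW, Gv}.

\begin{lem} \label{L:pivots}
If $x$ admits pivots each of which is a product of $r\geq1$ commutators in $GL(N)$, then $x$ is a product of $r$ commutators.
\end{lem}

\Pf
Suppose that $r=1$, and let $z_i=[a_i,b_i]$. Choose $t_i>0$ so that the spectra of the $t_ia_i$ are pairwise disjoint. Then $x$ is similar to $AB$, where
$$
A=T_-\diag(t_ia_i)\ ,\qquad B=\diag(t_i^{-1}b_ia_i^{-1}b_i^{-1})\,T_+\ .
$$
By Rosenblum's theorem \cite{Ro}, the map $X\mapsto aX-Xb$ is bijective on a unital Banach algebra when $a$ and $b$ have disjoint spectra. Hence a triangular matrix whose diagonal entries have pairwise disjoint spectra is similar to its diagonal part. It follows that $B$ is similar to $A^{-1}$, so $AB$ is a commutator.

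In general, write $\diag(z_i)=D_1D'$, where $D_1$ is diagonal with commutator entries and $D'$ is a product of $r-1$ such matrices. Then
$$
T_-D_1D'T_+=\bigl(T_-D_1(D'T_+D'^{-1})\bigr)D'\ .
$$
The first factor is a commutator by the case $r=1$, and $D'$ is a product of $r-1$ commutators.
\EPf

\begin{lem} \label{L:sourour}
Let $n\geq2$, and let $x\in M_n(N)$ be invertible with an invertible off-diagonal entry. Then there is $y\in GL(N)$ such that $x$ admits the pivots $1,\ldots,1,z,z^{-1}y$ for every $z\in GL(N)$.
\end{lem}

\Pf
Let $e_1,\ldots,e_n$ be the standard basis of the right module $N^n$. After permuting it, we may assume that $x_{21}$ is invertible. Then $e_1,xe_1,e_3,\ldots,e_n$ is again a basis. We argue by induction on $n$.

Let $n=2$, and write $x^2e_1=e_1\beta+xe_1\delta$. The element $\beta$ is invertible because $x$ is. In the basis $e_1$, $xe_1-e_1z$, the matrix of $x$ is
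$$
\begin{pmatrix}z&\beta+z(\delta-z)\\1&\delta-z\end{pmatrix}\ .
$$
Elimination gives the pivots $z$ and $-z^{-1}\beta$, so we take $y=-\beta$.

Let $n\geq3$. Replacing $e_2$ by $xe_1-e_1$, we may assume that the first column of $x$ is $(1,1,0,\ldots,0)^T$. Since $x$ is invertible and $x_{31}=0$, there are $b_j\in N$ with $\sum_{j\geq2}x_{3j}b_j=1$. Invertible elements are norm dense in $N$, as the polar decomposition shows. Approximating $b_3$ by one and multiplying on the right by its inverse, we find $k_j\in N$ such that $x_{33}+\sum_{j\neq1,3}x_{3j}k_j$ is invertible. Replace $e_3$ by $e_3+\sum_{j\neq1,3}e_jk_j$. This preserves the first column and makes $x_{33}$ invertible.

Next replace $e_3$ by $e_3+e_1h$, with $h\in N$. The first column is again preserved, $x_{23}$ becomes $x_{23}+h$, and $x_{13}$ becomes $x_{13}+h-hx_{33}$. Thus $x_{23}-x_{13}$ changes by $hx_{33}$, and we choose $h$ to make it equal to $1$. Eliminating with the pivot $x_{11}=1$, we obtain
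$$
x=\begin{pmatrix}1&0\\ *&1\end{pmatrix}\begin{pmatrix}1&0\\0&x'\end{pmatrix}\begin{pmatrix}1&*\\0&1\end{pmatrix}\ ,
$$
where $x'\in M_{n-1}(N)$ is invertible and has the off-diagonal entry $x_{23}-x_{13}=1$. A similarity of $x'$ extends to a similarity of $x$ that preserves this form. The induction hypothesis for $x'$ finishes the proof.
\EPf

\begin{lem} \label{L:entry}
If $x\in M$ is non-scalar, there is an identification $M=M_n(N)$, $n\geq2$, in which $x_{21}$ is invertible.
\end{lem}

\Pf
Some projection $p$ has $b=(1-p)xp\neq0$, since otherwise $x$ would commute with all projections. Let $b=v|b|$ be the polar decomposition. By Lemma \ref{L:cut}, for large $n$ there is a projection $e\leq p$ of trace $1/n$ which commutes with $|b|$ and on which $|b|$ is bounded below. Put $f=vev^*\leq1-p$. Then $fxe=v|b|e$ maps the range of $e$ invertibly onto that of $f$. Take $e$ and $f$ as the first two diagonal matrix units.
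\EPf

\noindent\emph{Proof of Theorem \ref{T:invertible}.}
Commutators have determinant one because $\Delta$ is a homomorphism. Conversely, let $\ell\geq1$ be the least integer such that, in every $\II$ factor, each invertible element of determinant one is a product of $\ell$ commutators. By Proposition \ref{P:seven}, $\ell$ exists.

Let $\Delta(x)=1$. If $x$ is scalar, it is a commutator by Lemma \ref{L:scalar} (1). Otherwise, Lemmas \ref{L:entry} and \ref{L:sourour} give $M=M_n(N)$ and an element $y\in GL(N)$. The triangular factors $T_\pm$ have determinant one (they are commutators, by Lemma \ref{L:pivots}), so $\Delta(y)=1$. Thus $y$ is a product of $\ell$ commutators in $GL(N)$. We can therefore choose $z$ so that both $z$ and $z^{-1}y$ are products of $\lceil\ell/2\rceil$ commutators. By Lemma \ref{L:pivots}, the same is true of $x$. Hence $\ell\leq\lceil\ell/2\rceil$, that is, $\ell=1$.
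\EPf

\section{Examples} \label{S:examples}

We first recall why the number four cannot be lowered (cf.\ \cite{HK, BNS}). Suppose that $\lambda\in\T$ is a product $s_1s_2s_3$ of symmetries. Then $\lambda s_3=s_1s_2$ is conjugate to its inverse. Its spectrum is therefore a nonempty subset of $\{\lambda,-\lambda\}$ that is stable under complex conjugation. This forces $\lambda^4=1$.

Next, both restrictions in Theorem \ref{T:polygon} are necessary. A scalar of infinite order cannot be cut into equal blocks with product $1$. Nor can $n$ be chosen independently of $u$. For suppose that $\spec(u)$ lies in the arc $\{e^{it}:\theta\leq t\leq2\theta\}$, with $\theta>0$ small. Each $u_j$ is then within $\theta/2$ of $e^{3i\theta/2}$, so $u_1\cdots u_n=1$ implies $|e^{3in\theta/2}-1|\leq n\theta/2$. This is false when $n\theta\leq1$.

Finally, Theorem \ref{T:polygon} solves the Waring problem for $U(M)$. For compact Lie groups, compare \cite{HLS}.

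\begin{cor}
Let $w_1$, $w_2$ be nontrivial elements of a finitely generated free group $F$, and let $M$ be a $\II$ factor. Then every $u\in U(M)$ is the product of a value of $w_1$ and a value of $w_2$ on $U(M)$.
\end{cor}

\Pf
Let $w\in F$ be nontrivial, and let $n$ be a power of two. Free groups are residually finite $2$-groups, so $w^n\neq1$ in some finite $2$-group quotient of $F$. Dividing by a central subgroup of order two changes the order of $w$ by a factor of at most two. Hence $w$ has order exactly $n$ in some finite quotient. Realize the regular representation of this quotient in a unital matrix subalgebra of $M$. The resulting value of $w$ has each $n$-th root of unity as an eigenvalue, with spectral projection of trace $1/n$. All unitaries with this property are conjugate in $M$. For non-scalar $u$, the corollary now follows from Theorem \ref{T:polygon}.

It remains to show that each $\lambda\in\T$ is a value of $w$. Let $F_j$ be the lower central series of $F$, and choose $j$ with $w\in F_j\setminus F_{j+1}$. The group $A=F_j/F_{j+1}$ is free abelian and central in the nilpotent group $\Lambda=F/F_{j+1}$. Choose a character $\chi$ of $A$ with $\chi(w)=\lambda$. Its extension by zero is a normalized trace on $\Lambda$. The normalized traces extending $\chi$ form a closed face of the set of all normalized traces, so one of them is extreme. Its GNS representation generates a finite factor in which $w=\lambda$. Since $\Lambda$ is amenable, this factor is a matrix algebra or the hyperfinite $\II$ factor \cite{Co}, and so it embeds unitally in $M$.
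\EPf

\end{document}
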